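\documentclass[reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{assumptions*}{Assumptions}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eul}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Eu}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle#1\rangle}
\newcommand{\Av}[1]{\Bigl\langle#1\Bigr\rangle}
\newcommand{\avv}[1]{\langle\!\langle#1\rangle\!\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}
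\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Ballistic transport in nonamenable random media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 81Q10; Secondary: 47B80, 82B44}
\keywords{Ballistic transport, delocalization, Anderson model, nonamenable groups, hyperbolic lattices}

\begin{abstract}
We prove that absolutely continuous spectrum is equivalent to ballistic transport in mean for the Anderson model on every graph which is periodic under a nonamenable group. This holds at every disorder strength, for a class of single-site laws containing the uniform and Gaussian ones. We also show that the delocalized phase is an open subset of the energy--disorder plane, so that absolutely continuous spectrum always comes in intervals on which it is pure. The result covers all nonamenable Cayley graphs, regular hyperbolic tilings, and their products with $\mathbb Z^d$.
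\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background}
A state in the absolutely continuous (AC) subspace of a Schr\"odinger operator eventually leaves every finite set. The spectral type alone says little about the speed at which it does so. The general estimates \cite{La} bound the time spent in a set by its volume, and on a graph of exponential growth this only gives a displacement of order $\log t$. The motion is \emph{ballistic} if the displacement is of order $t$.

For the Anderson model, ballistic transport in the time-averaged sense was proved by Klein \cite{Kl} on the regular tree at weak disorder, and by Aizenman and Warzel \cite{AW12} throughout the AC spectrum of that tree. Klein and Sadel \cite{KS} treated the weakly disordered Bethe strip, and Boutet de Monvel and Sabri \cite{BS} a class of weakly disordered universal covers. These proofs use the recursive structure of a tree. In \cite{AW12,BS}, for instance, the current through each edge points away from the source and controls the intensity of the wave. On a graph with cycles the current has no sign.

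AC spectrum is now known on graphs which are far from trees. Becker and Oltman \cite{BO} established it on the hyperbolic square lattice and on its products with $\mathbb Z^d$. They point out that their results do not give transport and, for the uniform law, do not give an interval of energies. Any passage from AC spectrum to ballistic motion has to use the geometry. Indeed on $\mathbb Z^d$, $d\geq3$, where AC spectrum was recently obtained in \cite{OAI}, the motion should be diffusive; see \cite{Gao} for a proposed proof in a range of energies.

We show here that nonamenability is enough.

\subsection{Contents}
Section~\ref{sec:model} states the main result, Theorem~\ref{thm:main}, and reduces it to a lower bound on the Green function. We also show there that sharp resonances occur with positive probability, however weak the disorder.

In Section~\ref{sec:leads} we hide the potential at some resonant sites and replace it by absorbing leads. The transmission probabilities between the leads form a Markov kernel. Restoring one hidden potential acts on this kernel, on average, almost as the elimination of a vertex acts on an electrical network. We prove that if the kernel has small $\ell^2$ norm at the start, then its entropy per unit volume stays positive until all potentials are restored. This is a criterion for ballistic transport at a single scale, which is why the phase is open.

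In Section~\ref{sec:sparse} we verify the criterion at almost every energy of the AC spectrum. Nonamenability is used only there. Section~\ref{sec:epi} lists what remains open, and Appendix~\ref{sec:app} contains two technical estimates.

Several ideas are borrowed. The equivalence of Cauchy disorder and absorption is due to Lloyd \cite{Ll}, fictitious leads to B\"uttiker \cite{Bu}, and the cancellation of the mean scattering amplitude is the coherent potential condition of Soven \cite{So}. Progressive replacement of damping by true randomness, with control of the network of squared Green functions, is the method of \cite{OAI} at weak disorder. The link between spectral radius, entropy and speed comes from random walks on groups \cite{KV}. The removal of finite sets of poor expansion is modelled on Vir\'ag \cite{Vi}, and the regularization in Appendix~\ref{sec:mart} on the barrier method of \cite{BSS}.

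\section{The Anderson model on nonamenable graphs}\label{sec:model}
\subsection{The Schr\"odinger operator}

\begin{assumptions*}\leavevmode
\begin{itemize}
\item $X$ is a connected, locally finite graph with distance $d$ and adjacency matrix $\mathcal A$. A nonamenable group $\Gamma$ of automorphisms acts freely on the vertices, with a finite fundamental domain $\F$.
\item $W$ is a real $\Gamma$-periodic potential.
\item The $(V_x)_{x\in X}$ are i.i.d.\ with law $\nu$. This law has a bounded density $\rho$, which is positive a.e.\ on an interval $I$, bounded or not, and vanishes outside $I$.
\end{itemize}
\end{assumptions*}

Let $H_\lambda=\mathcal A+W+\lambda V$ on $\ell^2(X)$. For a Borel set $B\subset\R$ put
\[
\Pi_{B,\eta}(c)\coloneqq\sum_{x\in\F}\E\,2\eta\int_0^\infty\eul^{-2\eta t}
\norm{\one_{\{d(x,\cdot)\geq c/\eta\}}\eul^{-\ii tH_\lambda}\one_B(H_\lambda)\delta_x}^2\,\dd t.
\]
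This is the mass which has travelled a distance $c/\eta$ in a time of order $1/\eta$.

\begin{theorem}\label{thm:main}
There is a deterministic open set $\mathcal O\subset\R\times(0,\infty)$ whose slices $O_\lambda=\{E:(E,\lambda)\in\mathcal O\}$ have the following properties, for every $\lambda>0$.
\begin{enumerate}
\item[(i)] Almost surely, $\one_{O_\lambda}(H_\lambda)$ is the projection onto the AC subspace, and every $\delta_x$ has positive spectral density a.e.\ on $O_\lambda$.
\item[(ii)] If $B\cap O_\lambda$ has positive Lebesgue measure, then $\liminf_{\eta\downarrow0}\Pi_{B,\eta}(c)>0$ for some $c>0$. In particular, for every $\beta>0$,
\[
\liminf_{\eta\downarrow0}\eta^\beta\sum_{x\in\F}\E\,2\eta\int_0^\infty\eul^{-2\eta t}
\norm{d(x,\cdot)^{\beta/2}\eul^{-\ii tH_\lambda}\one_B(H_\lambda)\delta_x}^2\,\dd t>0.
\]
\item[(iii)] Otherwise $\lim_{\eta\downarrow0}\Pi_{B,\eta}(c)=0$ for every $c>0$.
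\end{enumerate}
\end{theorem}

\begin{example}[universal covers]
If a finite connected graph has two independent cycles, its fundamental group is nonamenable and the theorem applies to its universal cover. For our laws $\nu$, this gives the conclusion of \cite[Theorem 4.3]{BS}, summed over $\F$, on the whole AC spectrum. No condition on degrees, cone types, disorder strength or inverse moments is needed.
\end{example}

\begin{example}[hyperbolic lattices]
Let $X$ be the product of $\mathbb Z^d$, $d\geq0$, with the tiling $\{4,5\}$, let $W=0$, and let $\nu$ be uniform on $[-1,1]$. By \cite[Theorem 1.2]{BO} there is AC spectrum for $0<\lambda\leq2$. Hence, for each such $\lambda$, there is an interval of purely AC spectrum on which transport is ballistic.
\end{example}

\subsection{Green functions}
We absorb $\lambda$ in $\nu$ and write $H=\kappa(\mathcal A+W)+V$. Here $\kappa=1$, except where we say that $\kappa$ is close to $1$. Up to a scalar factor, varying $\kappa$ amounts to varying $\lambda$. Let $G=(H-\zeta)^{-1}$, where $\zeta=E+\ii\eta$ and $0<\eta\leq1$.

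For $\Gamma$-covariant random functions $f$ and kernels $Y$ we write
\[
\av f=\E\sum_{x\in\F}f(x),\quad \avv Y=\Av{\sum_yY(x,y)},\quad
\tr Y=\av{Y(x,x)},\quad\norm Y_2^2=\avv{|Y|^2},
\]
and $\av f_M=\av{\one_Mf}$. Products inside $\avv{\cdot}$ are entrywise. Invariance gives the \emph{mass transport principle} $\avv{Y(x,y)}=\avv{Y(y,x)}$, so $\tr$ is a finite trace on bounded covariant operators.

We have $G(x,x)=(V_x-\Sigma_x)^{-1}$, where $\Im\Sigma_x>0$ and $\Sigma_x$ does not depend on $V_x$. We shall use the bounds
\begin{equation}\label{eq:basic}
\int_\R\Im G(x,x)\,\dd V_x\leq\pi,\qquad
\eta\sum_y\eul^{c\eta d(x,y)}|G(x,y)|^2\leq2\Im G(x,x).
\end{equation}
They remain true if some of the potentials have negative imaginary part, see Appendix~\ref{sec:upper}. The speed at energy $E$ is measured by
\[
m(E,\eta)\coloneqq\eta^2\avv{d(x,y)|G(x,y)|^2}.
\]

\begin{lemma}\label{lem:dich}
There is a Borel set $\mathcal S$ such that, for a.e.\ $E\in\mathcal S$, almost surely $\Im G(x,x;E+\ii0)>0$ for all $x$, and for a.e.\ $E\notin\mathcal S$ all these numbers vanish almost surely. The projection onto the AC subspace is almost surely $\one_{\mathcal S}(H)$. Moreover $\lim_{\eta\downarrow0}m(E,\eta)=0$ for a.e.\ $E\notin\mathcal S$.
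\end{lemma}

The first two statements are of a familiar type, compare \cite{AW12,OAI}.

\begin{proof}
The function $G(x,y;\cdot)$ is of bounded type, and it is not identically zero because its leading term at $\ii\infty$ counts geodesics. So for a.e.\ $E$ all boundary values are almost surely finite and nonzero. Changing $V_w$ by $v$ replaces $G(x,x)$ by
\[
G(x,x)-\frac{vG(x,w)^2}{1+vG(w,w)}.
\]
The imaginary part is rational in $v$. Thus the event $\{\Im G(x,x)>0\}$ is almost surely unchanged by resampling any one potential, and has probability $0$ or $1$. If $\Im G(w,w)>0$, the displayed expression traces a circle, so $\Im G(x,x)>0$ for a.e.\ $v$. This defines $\mathcal S$.

The singular part of the spectral measure of $\delta_x$ is carried by the energies where $\Sigma_x$ has no boundary value in the open upper half-plane. That set does not depend on $V_x$ and meets $\mathcal S$ in a null set. Spectral averaging, which is the first bound in \eqref{eq:basic}, shows that $\mathcal S$ carries no singular spectrum.

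Finally, $\psi=G(\cdot,x)$ satisfies $\eta|\psi(y)|^2=\sum_{y'\sim y}\Im\overline{\psi(y)}\psi(y')$ for $y\neq x$. Multiply by $d(x,y)$, sum by parts and use mass transport to get
\[
m(E,\eta)\leq\sum_{y\in\F}\sum_{y'\sim y}\E\,\eta\sum_x\bigl|\Im\overline{G(y,x)}G(y',x)\bigr|.
\]
The Gram matrix of $\sqrt\eta\,G(y,\cdot)$ and $\sqrt\eta\,G(y',\cdot)$ is the real matrix $g=\Im G|_{\{y,y'\}}$. Subtracting a real multiple of the first vector from the second does not change the inner sum, which is therefore at most $\sqrt{\det g}$. Minami's estimate \cite{Mi} states that $\E\det g\leq\pi^2\norm\rho_\infty^2$. For a.e.\ $E\notin\mathcal S$ we have $g\to0$ almost surely, so $\E\sqrt{\det g}\to0$.
\end{proof}

The rest of the paper proves the converse, in a locally uniform form.

\begin{theorem}\label{thm:green}
For a.e.\ $E\in\mathcal S$ there is $c>0$ such that $m(E',\eta)\geq c$ for the operator $\kappa(\mathcal A+W)+V$, whenever $|E'-E|$, $|\kappa-1|$ and $\eta$ are less than $c$.
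\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal O$ be the set of $(E,\lambda)$ having a neighborhood on which $m\geq c$ for all $\eta<c$, for some $c>0$. It is open. By Lemma~\ref{lem:dich} and Theorem~\ref{thm:green}, $O_\lambda$ agrees up to a null set with the set $\mathcal S$ of $H_\lambda$. Deterministic null sets carry no spectrum, so (i) follows.

As in \cite[Lemma 2.1]{AW12}, the Plancherel identity gives
\[
\Pi_{B,\eta}(c)=\frac1\pi\int_B\eta\avv{\one_{\{\eta d\geq c\}}|G|^2}\,\dd E+o(1).
\]
Indeed, the squared error made in replacing $\one_B(H)$ by $\one_B(E)$ is the integral of $|\one_B(E)-\one_B(E')|$ against the Poisson kernel in $E$ and the mean spectral measure in $E'$. It tends to zero since that measure is AC. The integrand above is at most $m/c$, and at most $\av{\Im G(x,x)}$, which is bounded and has uniformly small tails in $E$. This gives (iii).

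By \eqref{eq:basic}, $\eta d$ has bounded second moment under the weights $\eta|G|^2$. Hence
\[
m\leq Cc+C\bigl(\eta\avv{\one_{\{\eta d\geq c\}}|G|^2}\bigr)^{1/2}.
\]
Integrating over a compact subset of $B\cap O_\lambda$ of positive measure gives (ii).
\end{proof}

\subsection{Resonances}
We first show that the local density of states can always be increased by a perturbation of size $\eta$.

\begin{lemma}\label{lem:amp}
There is an absolute $c>0$ with the following property. For any real potential $V$, vertex $o$ and $\zeta=E+\ii\eta$, there are a real potential $v$ and a point $\zeta'$ with $\norm v_\infty\leq\eta/2$, $|\zeta'-\zeta|\leq\eta/2$ and
\[
\Im(H+v-\zeta')^{-1}(o,o)\geq(1+c)\Im(H-\zeta)^{-1}(o,o).
\]
\end{lemma}

\begin{proof}
Suppose that there are counterexamples with $c\to0$. Rescale so that $\zeta=\ii$, and choose a real multiple $\phi$ of $\delta_o$ such that $\psi=(H-\ii)^{-1}\phi=f+\ii g$ has norm one, with $f,g$ real. The positive harmonic functions $\Im(\phi,(H-\cdot)^{-1}\phi)$ converge along a subsequence. The limit has a local maximum at $\ii$, so it equals $1$. Thus the spectral measures of $\phi$ converge vaguely to $\dd x/\pi$. Since $f=H(H^2+1)^{-1}\phi$,
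\[
\liminf\,(f,(H^2+1)^{-1}f)\geq\frac1\pi\int\frac{x^2\,\dd x}{(1+x^2)^3}=\frac18.
\]
For real $\chi$ with $|\chi|\leq1$ and $0<\theta\leq1/2$, the resolvent expansion gives
\[
\Im(\phi,(H+\theta\chi-\ii)^{-1}\phi)=1-2\theta\sum\chi fg
+\theta^2\Im(\chi\bar\psi,(H-\ii)^{-1}\chi\psi)+O(\theta^3).
\]
The choice $\chi=-\operatorname{sign}(fg)$ forces $\sum|fg|\to0$. For $\chi=\one_{\{|f|>|g|\}}$ we then have $\norm{\chi\psi-f}^2\leq\sum|fg|\to0$. The right-hand side is therefore at least $1+\theta^2/8-C\theta^3-o(1)$, a contradiction.
\end{proof}

Let $\varpi(\omega)$ be the harmonic measure of $I$ seen from a point $\omega$ of the upper half-plane.

\begin{proposition}\label{prp:res}
For a.e.\ $E\in\mathcal S$ there is $o\in\F$ such that the random variable $\varpi(\Sigma_o(E+\ii0))$ has essential supremum $1$.
\end{proposition}

\begin{proof}
Call $E$ \emph{accessible} if $\limsup_{\eta\downarrow0}\Im G(o,o;E+\ii\eta)>0$ for some $o\in\F$ and some potential whose values lie in $I$ at a uniformly positive distance from $\partial I$.

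Let $E$ belong to the almost sure spectrum and let $r$ be small. Move the values of a typical potential by at most $2r$, so that they are at distance $\geq2r$ from $\partial I$. After a translation, the new spectral measure of some $\delta_o$, $o\in\F$, charges $(E-3r,E+3r)$. The above $\limsup$ is positive at almost every point for this measure. Adding constants of modulus less than $r$ to the potential, we find an interval of length $2r$ of accessible energies in $(E-4r,E+4r)$. By the Lebesgue density theorem, a.e.\ $E$ in the spectrum is accessible.

Let $k_o(E)$ be the essential supremum over $V$ of the boundary value of the bounded harmonic function $\varpi(\Sigma_o(\zeta))$. Then $\varpi(\Sigma_o(\zeta))$ is at most the Poisson integral of $k_o$. This holds for a.e.\ $V$, and hence by continuity for every $V\in I^X$. Let $E$ be accessible, and such that these Poisson integrals converge nontangentially to $k_o(E)$.

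Take $\eta_j\downarrow0$ with $\Im G(o,o;E+\ii\eta_j)\geq c_0$, and apply Lemma~\ref{lem:amp} $n$ times. For fixed $n$ and large $j$, the resulting potentials $V^j$ stay in $I$, away from $\partial I$, and the resulting points $\zeta_j$ tend to $E$ nontangentially. Moreover $|V^j_o-\Sigma_o(\zeta_j)|\leq c_0^{-1}(1+c)^{-n}$. Letting $j\to\infty$ and then $n\to\infty$ gives $k_o(E)=1$.
\end{proof}

\section{Scattering between leads}\label{sec:leads}
\subsection{Preliminaries}
In this section $\kappa$ may be any number close to $1$. Fix $\omega$ with $b=\Im\omega>0$. For $M\subset X$, let $G_M$ be the resolvent at $\zeta$ of the operator obtained by replacing $V_z$ by $\bar\omega$ for $z\in M$. The points of $M$ are called \emph{leads}. The set of \emph{channels} is $M\sqcup\hat X$, where $\hat X$ is a copy of $X$, and the notation $\avv\cdot$ extends to it. Put $k_x=\sqrt b$ on $M$ and $k_x=\sqrt\eta$ on $\hat X$. Since $\Im G_M=G_M^*(\eta+b\one_M)G_M$, the symmetric matrix
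\[
S(x,y)=\delta_{xy}+2\ii k_xk_yG_M(x,y)
\]
is unitary. Let $S^\circ$ be its off-diagonal part, and let $P(x,y)=|S^\circ(x,y)|^2$. For $z\in M$ set
\[
s_z=S(z,z),\qquad p_z=1-|s_z|^2=\sum_yP(z,y),\qquad q_z=\sum_{y\in M}P(z,y)^2.
\]

To \emph{close} the lead $z$ is to replace $\bar\omega$ by a real value $v$. By the rank one formula, this changes $S$ on the other channels into
\begin{equation}\label{eq:close}
S(x,y)+\tau S(x,z)S(z,y),\qquad
\tau=\tau_{s_z}(u)\coloneqq\frac u{1-s_zu},\qquad u=\frac{v-\bar\omega}{v-\omega}.
\end{equation}
We call $u$ the \emph{phase} of $v$. Harmonic measure from $\omega$ corresponds to the uniform probability $\dd u$ on the circle. With $p=1-|s|^2$ we have
\begin{equation}\label{eq:tau}
\int\tau_s\,\dd u=\int\tau_s^2\,\dd u=0,\qquad p|\tau_s|^2=1+2\Re(s\tau_s),\qquad|\tau_s|\leq2/p.
\end{equation}
A uniform phase would thus change $P(x,y)$ on average by $P(x,z)P(z,y)/p_z$. A bounded potential cannot produce a uniform phase, but we can still cancel the mean of $\tau_s$ for one prescribed value of $s$.

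\begin{lemma}\label{lem:laws}
For $\delta>0$ there is $\delta_0>0$ such that any subset $J$ of the circle of measure $\geq1-\delta_0$ carries probability densities $\varphi_\sigma$, $|\sigma|\leq1/4$, which satisfy, on $J$ and for all $|s|<1$,
\[
|\varphi_\sigma-1|\leq\delta,\qquad|\varphi_\sigma-\varphi_{\sigma'}|\leq\delta|\sigma-\sigma'|,\qquad
\sqrt{1-|s|^2}\,\Bigl|\int\tau_s\varphi_\sigma\,\dd u\Bigr|\leq\delta|s-\sigma|.
\]
\end{lemma}

\begin{proof}
Take $\varphi_\sigma=\one_J(1+a_0+a_1\Re\tau_\sigma+a_2\Im\tau_\sigma)$ and impose $\int\varphi_\sigma=1$, $\int\tau_\sigma\varphi_\sigma=0$. By \eqref{eq:tau}, the three functions $1,\Re\tau_\sigma,\Im\tau_\sigma$ are orthogonal on the circle. So this linear system has a solution which is $O(\delta_0)$ together with its $\sigma$-derivatives. For $|s|\leq1/2$, write the last integral as $\int(\tau_s-\tau_\sigma)(\varphi_\sigma-1)$. For $|s|>1/2$, write it as $\int\tau_s(\varphi_\sigma-1)$, and use Cauchy--Schwarz and $|s-\sigma|\geq1/4$.
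\end{proof}

We assume that $J$ consists of the phases of a bounded set of reals. A \emph{configuration} is a covariant random set $M$ together with $\Gamma$-invariant \emph{revealed data}. These data determine $M$, the potential off $M$, and numbers $(\sigma_z)_{z\in M}$. Given the data, the phases of the $V_z$, $z\in M$, are required to be independent with densities $\varphi_{\sigma_z}$. The \emph{detuning} is
\[
D=\av{|s-\sigma|^2}_M.
\]

We shall close the leads at independent exponential times, with rates $c_z\in[1,3]$ and independent phases. Write $\Eu$ for the average over the phase at $z$, and $e_z=\Eu\tau$. Each entry of $S$ is a sum of its jumps \eqref{eq:close}, so expectations of functions of one entry can be differentiated by summing rates times mean jumps (Appendix~\ref{sec:upper}). Terms linear in $e$ will be bounded by
\begin{equation}\label{eq:coh}
\Bigl|\Bigl\langle\!\!\Bigl\langle Y(x,y)\sum_{z\in M}c_ze_zS^\circ(x,z)S^\circ(z,y)\Bigr\rangle\!\!\Bigr\rangle\Bigr|
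\leq2\norm Y_2\av{c^2p|e|^2}_M^{1/2},
\end{equation}
which holds since $\norm{S^\circ}\leq2$. For example, $s_x$ jumps by $\tau S(x,z)^2$. If the $\sigma_z$ are constant in time, mass transport therefore gives
\begin{equation}\label{eq:D}
\bigl|D'+\av{c|s-\sigma|^2}_M-\av{c\,q\,\Eu|\tau|^2}_M\bigr|\leq4D^{1/2}\av{c^2p|e|^2}_M^{1/2}.
\end{equation}

The next inequality describes the effect of one closing on a convex function of $P$.

\begin{lemma}\label{lem:one}
Let $0<\alpha\leq1$. Let $f\colon[0,\infty)\to(0,1]$ be convex and nonincreasing, with $f'$ locally absolutely continuous, $-f'\leq\alpha f$ and $(1-\eul^{-v})^2f''(v)\leq\alpha f(v)$. Put $F(P,Q)=Pf(\log(1+Q/P))$. If $w\in\mathbb C$, $Q,Q'\geq0$, $0\leq\gamma\leq1$, and $a$ is a complex random variable with $|a|\leq A$, then
\[
\Eu F\bigl(|w+a|^2,\eul^{-\gamma}(Q+Q')\bigr)\leq(1+C\alpha\gamma)F+2\partial_PF\Re(\bar w\,\Eu a)+C|\Eu a|^2
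+F\bigl(\Var a+C\alpha A^2,Q'/\eul\bigr).
\]
Here $C$ is absolute, and $F$, $\partial_PF$ without arguments are evaluated at $(|w|^2,Q)$.
\end{lemma}

\begin{proof}
The function $F$ is convex and homogeneous, hence subadditive. Writing $f$ for $F/P$, differentiation gives
\begin{equation}\label{eq:Fder}
\partial_PF=f-(1-\eul^{-v})f'\in[f,2f],\qquad0\leq P\,\partial_P^2F\leq2\alpha f.
\end{equation}
Also $f$ is nondecreasing in $P$, while $P^{-\alpha}f$ is nonincreasing.

Let $P_1=|w+a|^2$ and $P_0=\Eu P_1=|w+\Eu a|^2+\Var a$. Then $\Var P_1\leq32A^2P_0$. By \eqref{eq:Fder}, the first order Taylor remainder of $F$ at $P_0$ is at most $2\alpha f|_{P_0}(P_1-P_0)^2/P_0$. Since $\partial_PF\geq f$, we get $\Eu F(P_1,\cdot)\leq F(P_0+64\alpha A^2,\cdot)$. By subadditivity, the left-hand side of the claim is at most its last term plus
\[
F(|w+\Eu a|^2,\eul^{-\gamma}Q)\leq\eul^{\alpha\gamma}F(|w+\Eu a|^2,Q).
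\]
By \eqref{eq:Fder} again, $w\mapsto F(|w|^2,Q)$ has bounded Hessian. Thus
\[
F(|w+\Eu a|^2,Q)\leq F+2\partial_PF\Re(\bar w\,\Eu a)+C|\Eu a|^2\leq3F+C'|\Eu a|^2.
\]
Use the second bound for the part multiplied by $\eul^{\alpha\gamma}-1$.
\end{proof}

\subsection{A criterion for ballistic transport}

\begin{theorem}\label{thm:crit}
There are absolute constants $\delta,\theta\in(0,1/10)$ with the following property. Consider a configuration built on Lemma~\ref{lem:laws} with this $\delta$, with $|\sigma_z|\leq1/8$ and $n=\av{\one_M}>0$. Suppose that, at $\zeta=E+\ii\eta$, the revealed data determine a symmetric covariant set $\mathcal G\subset M\times M$ such that
\begin{equation}\label{eq:crit}
D\leq\theta n,\qquad\norm{P\one_{\mathcal G}}\leq\theta,\qquad\Av{\sum_{y:(x,y)\notin\mathcal G}P(x,y)}_M\leq\theta n.
\end{equation}
Here $P\one_{\mathcal G}$ is the entrywise restriction, its norm is the operator norm on $\ell^2(M)$, and $y$ runs over all channels. Then
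\[
n\leq C\bigl(m(E,\eta)+\eta\log(2/\eta)\bigr),
\]
where $C$ depends only on the graph and on $\nu$.
\end{theorem}

\begin{proof}
There are four steps. In Step 1 we close the leads and carry along a comparison kernel $Q$ of norm at most one. Step 2 shows that the error caused by $\Eu\tau\neq0$ decays exponentially. Step 3, the main point, shows that the mean of $P\log(1+Q/P)$ per unit volume stays bounded below. Step 4 converts this into distance. In Steps 1--3 all constants $C$ are absolute.

\step{Step 1.} Start with $Q=\theta^{-1}P\one_{\mathcal G}$. When $z$ is closed, put $R=Q(z,\cdot)+P(z,\cdot)$ and replace $Q$, on all the other channels, by
\begin{equation}\label{eq:Q}
\eul^{-\gamma}\bigl(Q(x,y)+\tfrac12R(x)R(y)\bigr),\qquad\gamma=\tfrac12\bigl(P(z,x)+P(z,y)\bigr).
\end{equation}
This preserves $\norm Q\leq1$. Indeed, write $Q_z,P_z$ for the two rows. Taking the Schur complement of $1-Q\geq0$ gives $Q+Q_zQ_z^T\leq1$ on the other channels. Also $\frac12RR^T\leq Q_zQ_z^T+P_zP_z^T$ and $P_zP_z^T\leq\diag P_z$. Hence $Q+\frac12RR^T\leq\diag\eul^{P_z}$. For a kernel with nonnegative entries, an upper bound on the form is a bound on the norm.

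To define $Q$ when infinitely many leads are closed, keep all the factors $\eul^{-\gamma}$, but add $\frac12RR^T$ only for $z$ in a finite set. The result increases with that set. Its limit is covariant, has norm at most one, and obeys \eqref{eq:Q} by monotone convergence.

For a small absolute $\alpha$, to be chosen before $\delta\leq\alpha$, set
\[
v=\log(1+Q/P),\qquad\beta_z=\sum_{y\in M}P(z,y)\eul^{-\alpha v(z,y)}\leq p_z,\qquad\mathcal B=\av\beta_M.
\]
Fix a final time $T$ and a small step $h$. At each time $t_j=jh$, call a lead \emph{regular} if
\[
\beta_z\leq1/100\quad\text{and}\quad|s_z-\sigma_z|\leq\eul^{-t_j/20}/200.
\]
During $[t_j,t_{j+1}]$, a regular lead has rate $c_z=1$, and $\sigma_z$ moves with constant velocity $(s_z-\sigma_z)(t_j)$. The other leads have $c_z=3$ and constant $\sigma_z$. Thus $|\sigma_z|\leq1/4$ at all times. A lead closed during this interval receives a phase with density
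\[
\tilde\varphi=\frac{\varphi_{\sigma_z(t_j)}-\eul^{-c_zh}\varphi_{\sigma_z(t_{j+1})}}{1-\eul^{-c_zh}}.
\]
By Lemma~\ref{lem:laws}, this is a probability density which is within $2\delta$ of $1$ on $J$. At time $T$, draw the remaining phases from the densities $\varphi_{\sigma_z(T)}$. By backward induction, given the history up to $t_j$, the eventual phases of the leads then open are independent with densities $\varphi_{\sigma_z(t_j)}$. So the final potential is i.i.d.\ with law $\nu$.

In Steps 1--3, $o(1)$ tends to zero as $h\to0$, uniformly on $[0,T]$, with $\eta$ and $T$ fixed. Within one step, the resolvent identity shows that a row of $S$ changes by $O(h)$ in mean square norm. The kernel $Q$ decreases only through the factors $\eul^{-\gamma}$, whose total exponent has $P$-weighted mean $O(h)$. Consequently
\begin{equation}\label{eq:freeze}
\av{|s(t)-s(t_j)|^2+(\beta(t)-\beta(t_j))_+}_M=o(1)\quad\text{for }t\in[t_j,t_{j+1}].
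\end{equation}
Lemma~\ref{lem:laws} gives $\sqrt{p_z}\,|e_z|\leq\delta|s_z-\sigma_z(t_{j+1})|+2\delta|s_z-\sigma_z|(t_j)$. Therefore
\begin{equation}\label{eq:e}
\av{p|e|^2}_M\leq C\delta^2D+o(1),\qquad\Eu|\tau|^2\leq(1+2\delta)/p.
\end{equation}

\step{Step 2.} Apply Lemma~\ref{lem:one} to each pair $x\neq y$ of leads, with $f(v)=\eul^{-\alpha v}$ and
\begin{equation}\label{eq:subst}
w=S(x,y),\quad a=\tau S(x,z)S(z,y),\quad A^2=\frac{4P(z,x)P(z,y)}{p_z^2},\quad Q'=\tfrac12R(x)R(y).
\end{equation}
In the last term of the lemma, the first argument is $kP(z,x)P(z,y)$ with $k\leq1.01/p_z+C\alpha/p_z^2$. The corresponding value of $v$ satisfies
\begin{equation}\label{eq:add}
v^*\geq v(z,x)+v(z,y)-\log(2\eul k).
\end{equation}
If $p_z>\sqrt\alpha$ and $\alpha$ is small, the sum of these terms over $x,y$ is at most $k(2\eul k)^\alpha\beta_z^2\leq1.1\beta_z^2/p_z$. If $p_z\leq\sqrt\alpha$, it is at most $kp_z^2\leq C\sqrt\alpha\,|s_z-\sigma_z|^2$, since $|s_z|$ is then close to $1$.

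The row and the column of $z$ disappear, which contributes $-2\beta_z$. We have $\sum_zc_z\gamma\leq3$. The linear terms are bounded by \eqref{eq:coh} with $\norm Y_2^2\leq C\mathcal B$. Using \eqref{eq:e},
\[
\mathcal B'\leq\av{c(-2\beta+1.1\beta^2/p)}_M+C\alpha\mathcal B+C\sqrt\alpha\,D+o(1).
\]
The expression in brackets is at most $-2.7\beta$ at irregular leads. At regular leads it is at most $-1.98\beta$, outside a set of density $o(1)$, by \eqref{eq:freeze}. Thus
\[
\mathcal B'\leq-1.96\,\mathcal B+C\sqrt\alpha\,D+o(1).
\]

Since $Q\leq1$ entrywise, $\eul^{-v}\geq P/2$, and so $q_z\leq2p_z^{1-\alpha}\beta_z$. Hence $q_z\Eu|\tau|^2\leq5\beta_z$ if $p_z>\sqrt\alpha$. Otherwise $q_z\Eu|\tau|^2\leq2\sqrt\alpha$. The motion of $\sigma$ adds to \eqref{eq:D} a decay at rate $2$ at the regular leads, up to $o(1)$. So
\[
D'\leq-2.9\,D+15\,\mathcal B+o(1).
\]
We can now fix $\alpha$ and $\delta$ so that $\Psi=\mathcal B+D/300$ satisfies $\Psi'\leq-1.9\Psi+o(1)$. If $\mathcal I_t$ is the set of irregular leads, we obtain
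\begin{equation}\label{eq:decay}
\Psi(t)\leq\Psi_0\eul^{-1.9t}+o(1),\qquad\av{\one_{\mathcal I_t}}\leq C\Psi_0\eul^{-1.8t}+o(1),\qquad\Psi_0\leq3\theta^\alpha n.
\end{equation}

\step{Step 3.} Let $g(x)=x-\frac23x^{3/2}$ on $[0,1]$ and $g(x)=\frac13$ for $x\geq1$. For a large absolute $U_0$ put
\[
U=U_0\eul^{1.7t},\qquad g_U(v)=Ug(v/U),\qquad j_U=U\partial_Ug_U=\tfrac U3\min(v/U,1)^{3/2}.
\]
Let $\Phi=\avv{P\,g_U(v)}$, where now all pairs of channels are included. Integrating $-g''(x)=\frac12x^{-1/2}\one_{\{x<1\}}$ twice, and using $(x+y)^{3/2}\leq\sqrt2(x^{3/2}+y^{3/2})$, we find
\begin{equation}\label{eq:g}
g_U(v_1+v_2)\geq g_U(v_1)+g_U(v_2)-0.83\bigl(j_U(v_1)+j_U(v_2)\bigr).
\end{equation}

The function $f=1-g_U/U$ satisfies the assumptions of Lemma~\ref{lem:one} with $2/U$ in place of $\alpha$. Use \eqref{eq:subst}, subtract the resulting inequality from the exact expansion of $\Eu|w+a|^2$, and multiply by $U$. The mean jump of $Pg_U(v)$ at $(x,y)$ is then at least
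\[
2U(1-\partial_PF)\Re(\bar w\,\Eu a)-CU|\Eu a|^2-C\gamma|w|^2-CA^2+g_U(v^*)\Var a.
\]
By concavity, $U(1-\partial_PF)=g_U-(1-\eul^{-v})g_U'$ lies in $[0,g_U]$. So the linear terms are bounded by \eqref{eq:coh} with $\norm Y_2^2\leq CU\Phi$. Summed over $x,y$, the next three terms cost at most $CUp_z|e_z|^2+C$.

Let $\ell_z=\sum_yP(z,y)g_U(v(z,y))$, so that the row and the column of $z$ cost $2\ell_z\leq U$. At irregular leads, and at leads with $|s_z|>1/2$, we accept this loss. At the other leads, $k\leq C$ in \eqref{eq:add}, and $\Var\tau\geq(1-C|e_z|)/p_z$ by \eqref{eq:tau}. The pairs $x=y$ are absent, but they would contribute at most $C$, because $Pv\leq Q\leq1$. By \eqref{eq:add} and \eqref{eq:g},
\[
\sum_{x\neq y}g_U(v^*)\Var a\geq2\ell_z-1.66\sum_yP(z,y)j_U(v(z,y))-C|e_z|\ell_z-C.
\]
These leads have rate one. The growth of $U$ adds $1.7\avv{Pj_U(v)}$ to $\Phi'$, which pays for the second term. Since $\av{\ell^2}_M\leq U\Phi$, we conclude that
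\[
\Phi'\geq-Cn\eul^{-t}-CU\bigl(D+\av{\one_{\mathcal I_t}}\bigr)-C\sqrt{UD\Phi}-o(1).
\]
By \eqref{eq:decay} and Young's inequality,
\[
\Phi'\geq-Cn\eul^{-t}-\eul^{-t/10}\bigl(CU_0\Psi_0+\Phi/20\bigr)-o(1).
\]
Therefore $\Phi(T)\geq\eul^{-1/2}\Phi(0)-Cn-CU_0\theta^\alpha n-o(1)$.

By \eqref{eq:crit} and $|\sigma_z|\leq1/8$, we have $\avv{P\one_{\mathcal G}}\geq n/2$. If $\log(1/\theta)\geq U_0$, it follows that $\Phi(0)\geq U_0n/6$. Choose $U_0$ large and then $\theta$ small. For every $T$ and all sufficiently small $h$, we get $\Phi(T)\geq n$.

\step{Step 4.} As $Q\leq1$, we have $n\leq\avv{P\log(1+1/P)}$ at time $T$. Let $T\to\infty$. The density of open leads tends to zero, so $\norm{G_M-G}_2\to0$. The exponential bound \eqref{eq:basic} allows us to pass to the limit, where $P(x,y)=4\eta^2|G(x,y)|^2$ for $x\neq y$.

Take $C_1$ large in terms of the maximal degree. Where $P\geq\eta^2\eul^{-C_1d}$, the logarithm is at most $C_1d+2\log(2/\eta)$. Elsewhere $P\log(1+1/P)\leq\sqrt P\leq\eta\eul^{-C_1d/2}$, which sums to $O(\eta)$. Since $\avv P\leq C\eta$ by \eqref{eq:basic}, the theorem follows.
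\end{proof}

\section{Sparse leads in the absolutely continuous spectrum}\label{sec:sparse}
\subsection{Preliminaries}
Fix $E\in\mathcal S$ outside the null sets of Lemma~\ref{lem:dich} and Proposition~\ref{prp:res}. Take $\delta$ from Theorem~\ref{thm:crit} and $\delta_0$ from Lemma~\ref{lem:laws}. By Proposition~\ref{prp:res}, the support of the law of some $\Sigma_o(E+\ii0)$ contains a nonreal point $\omega$ with $\varpi(\omega)>1-\delta_0$. We use this $\omega$ for the leads. We take for $J$ the phases of a sufficiently large bounded subset of $I$ on which $\rho$ is bounded below. The laws $\nu_\sigma$ on $\R$ with phase densities $\varphi_\sigma$ then satisfy $\nu_\sigma\leq K_0\nu$ for some $K_0$.

If $z$ is the only lead, then $s_z$ tends as $\eta\downarrow0$ to
\[
s_z^\infty=\frac{\omega-\Sigma_z(E+\ii0)}{\bar\omega-\Sigma_z(E+\ii0)},
\]
and $|s_o^\infty|<1/10$ with positive probability. Let $\eps\to0$, and let $R=R(\eps)\to\infty$ so slowly that $\eps$ times the volume of a ball of radius $2R$ tends to zero. Let $\sigma_z$ be the conditional expectation of $s^\infty_z$ given the potential on $B(z,R)\setminus\{z\}$. Then $\sigma_z\to s_z^\infty$ in $L^2$.

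Declare each vertex a \emph{candidate} with probability $\eps$, independently of everything else. A candidate $z$ with no other candidate in $B(z,R)$ is put in $M_0$ with probability
\[
\pi_z=K_0^{-1}\frac{\dd\nu_{\sigma_z}}{\dd\nu}(V_z)\,\one_{\{|\sigma_z|\leq1/8\}}.
\]
Each $\pi_z$ involves the potential at no other candidate. By Bayes' formula, we therefore obtain a configuration by revealing the candidates, $M_0$ and the potential off $M_0$. For small $\eps$ we have $c\eps\leq\av{\one_{M_0}}\leq C\eps$.

Close each lead, with its true value $V_z$, at an independent exponential time $t_z$ of rate one, and keep $\sigma_z$ constant. Every $M_t=\{z\in M_0:t_z>t\}$ is again a configuration. For small $\eps$,
\begin{equation}\label{eq:wegner}
\av{\Im G_{M_t}(x,x)}\leq C\quad\text{uniformly in $t$, $\zeta$ and $\kappa$.}
\end{equation}
Indeed, the event $x\in M_t$ contributes at most $C\eps/b$. As $V_x$ alone varies, $M_t$ takes at most $2^N$ values, where $N$ is the number of candidates in $B(x,R)$. Apply \eqref{eq:basic} to each value not containing $x$, and note that $\E2^N\to1$.

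Until Section~\ref{sec:end} we take $\kappa=1$ and $\zeta=E+\ii\eps/K$. The notation $o(\eps)$ refers to $\eps\to0$ with $K$ and $T$ fixed, uniformly for times in $[0,T]$.

\begin{lemma}\label{lem:small}
We have $D(t)=o(\eps)$ for $t\leq T$, and $\int_0^T\av q_{M_t}\,\dd t=o(\eps)$.
\end{lemma}

\begin{proof}
Since $|\tau|\geq1/2$ and $\av{p|e|^2}_M\leq\delta^2D$, \eqref{eq:D} gives $D'\geq-(1+4\delta)D+\av q_M/4$. Both quantities are thus at most $4\eul^{(1+4\delta)t_1}D(t_1)$, for any $t_1\geq T$.

Compare $G_{M_{t_1}}$ with $G_{\{z\}}$. By the resolvent identity and Cauchy--Schwarz, the squared difference between the two values of $s_z$ is at most $C\sum_{w\in M_{t_1}\setminus\{z\}}|G_{\{z\}}(z,w)|^2$. Candidates and clocks are independent of $V$, and $\sum_{w\in X}|G_{\{z\}}(z,w)|^2\leq1/(b\eta)$. Therefore
\[
D(t_1)\leq\eps\eul^{-t_1}\bigl(CK\eul^{-t_1}+o(1)\bigr).
\]
Let $\eps\to0$ and then $t_1\to\infty$.
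\end{proof}

For $z\notin M_t$, let $P^z(y)$ denote the row $P(z,y)$ in the system with leads $M_t\cup\{z\}$. The rows of two fixed vertices overlap.

\begin{lemma}\label{lem:overlap}
Let $z\neq z'$ and $\gamma_0>0$. There is $\gamma>0$ such that, for all small $\eps$ and uniformly in $t$ and $\eta$,
\[
\E\Bigl[\one_{\{z,z'\notin M_t\}}\sum_yP^z(y)\one_{\{P^{z'}(y)<\gamma P^z(y)\}}\Bigr]\leq\gamma_0.
\]
\end{lemma}

\begin{proof}
Let $\mathfrak g$ be a geodesic from $z$ to $z'$, and let $Z$ consist of $\mathfrak g$ and its neighbors. With probability tending to one, no candidate lies within distance $R+1$ of $Z$. On this event $M_t$ does not depend on the potentials on or next to $Z$, and these are i.i.d.

Let $\tilde S$ be the scattering matrix for the leads $M_t\cup\{z,z'\}$. Then $\tilde S(z,z')/2\ii b$ is an entry of the inverse of the Schur complement $L$ of the operator on $Z$. The exterior contributes to $L$ only on $Z\setminus\mathfrak g$, through finitely many entries of the Green function of $X\setminus Z$. These entries are uniformly tight, by the usual weak $L^1$ argument. Indeed, under a common shift of the potentials at its endpoints, such an entry is a linear combination of Borel transforms of measures of bounded mass, to which Kolmogorov's weak type inequality applies. So $\det L$ is tight.

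The relevant cofactor of $L$ is affine in each $V_x$, $x\in Z\setminus\mathfrak g$. The coefficient of the product of all these variables is the corner cofactor of the path $\mathfrak g$, namely $\pm1$. By induction on the number $N$ of variables, the cofactor has modulus less than $r^N$ with probability at most $2N\norm\rho_\infty r$. Hence $|\tilde S(z,z')|\geq c$ with probability at least $1-\gamma_0/2$, for some $c>0$.

Condition on such an $\tilde S$, which does not depend on $V_z,V_{z'}$. Put $a=\tilde S(z,y)$ and $a'=\tilde S(z',y)$. The factors $\tau$ for closing $z$ or $z'$ are bounded by $2/c^2$. By \eqref{eq:close},
\[
P^z(y)\leq C(|a|+|a'|)^2,\qquad P^{z'}(y)=|a'+\tau\tilde S(z,z')a|^2.
\]
For small $\gamma$, the inequality $P^{z'}(y)<\gamma P^z(y)$ forces $|a'|\leq C|a|$, and confines the phase of $V_z$ to a set of diameter $C\sqrt\gamma$. Its probability tends to zero with $\gamma$, uniformly in $y$. Finally $\sum_y(|a|+|a'|)^2\leq4$.
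\end{proof}

A \emph{test kernel} is a real, bounded, covariant, positive semidefinite operator $\Lambda$ on $\ell^2(M_0)$ with $\Lambda(x,x)\leq1$. It may depend on all the potentials and all the clocks. For $z\in M_t$, consider the following kernels on $M_t\setminus\{z\}$: the change $\Delta^1_z$ of $P$ when $z$ is closed,
\[
\Delta^2_z(x,y)=P(z,x)P(z,y)/p_z,\qquad\text{and}\qquad\Delta_z^3(x,y)=\delta_{xy}P(z,x).
\]
Write $\Lambda\cdot\Delta=\sum_{x,y}\Lambda(x,y)\Delta(x,y)$. Quantities at time $t_z$ are evaluated just before the closing. Although a test kernel can see the future, it cannot profit from this.

\begin{lemma}\label{lem:mart}
For $i=1,2,3$, uniformly in test kernels $\Lambda$ and in $0\leq t\leq t'\leq T$,
\[
\av{\one_{\{t<t_z\leq t'\}}\Lambda\cdot\Delta^i_z(t_z)}_{M_0}=\int_t^{t'}\av{\Lambda\cdot\Eu\Delta_z^i(r)}_{M_r}\,\dd r+o(\eps).
\]
\end{lemma}

The proof is given in Appendix~\ref{sec:mart}.

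\subsection{Expansion}

\begin{proposition}\label{prp:exp}
For every $\theta>0$ there is $T$ such that the following holds for every $K$ and all sufficiently small $\eps$. Put $n=\av{\one_{M_T}}$. The data revealed at time $T$ determine a covariant set $M'\subset M_T$ with $\av{\one_{M_T\setminus M'}}\leq\theta n$ and $\norm{P|_{M'\times M'}}\leq\theta$.
\end{proposition}

\begin{proof}
Step 1 identifies the obstruction as a family of finite sets. In Step 2 we follow these sets back in time, and obtain almost invariant functions. In Step 3 we transfer these functions to the graph, where they contradict nonamenability.

\step{Step 1.} At time $T$, call a finite nonempty set $A\subset M_T$ an \emph{island} if $\sum_{x,y\in A}P(x,y)\geq\theta^2|A|/2$. Choose a maximal disjoint family of islands, measurably and covariantly in terms of $(M_T,V|_{X\setminus M_T})$. This is possible because the action of $\Gamma$ on these data is essentially free, and every Borel family of finite sets in a countable Borel equivalence relation has a maximal disjoint Borel subfamily \cite[Lemma 7.3]{KM}.

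Let $M'$ be the complement of the chosen islands. For finitely supported $f\geq0$ on $M'$, use
\[
f(x)f(y)\leq\tfrac\theta4\bigl(f(x)^2+f(y)^2\bigr)+\theta^{-1}\min\bigl(f(x)^2,f(y)^2\bigr)
\]
and decompose $f^2$ into level sets, none of which is an island. This gives $(f,Pf)\leq\theta\norm f^2$.

Suppose then that, for some $K$, the chosen islands have density more than $\theta n$ along a sequence $\eps\to0$. We show that $T$ is bounded. The constants below do not depend on $T\geq1$ or on $K$.

\step{Step 2.} Run a Markov chain which jumps from a lead $z\in M_0\setminus M_T$ to a channel $y$ with probability $P(z,y)/p_z$, evaluated at time $t_z$. It stops on $M_T\sqcup\hat X$. Let $\xi_x(A)$ be the probability of stopping in the chosen island $A$ when starting from $x$. We view $\xi_x$ as a vector indexed by the islands. Its Euclidean norm is at most one, and $\xi=0$ on $\hat X$. For $z\in M_t$ put
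\[
\bar\xi_z=\frac1{p_z}\sum_yP(z,y)\xi_y,\qquad\mathrm{var}_z=\sum_yP(z,y)|\xi_y-\bar\xi_z|^2.
\]
Thus $\xi_z=\bar\xi_z(t_z)$ if $t_z\leq T$. Define
\[
a(t)=\av{p|\xi|^2}_{M_t},\qquad w(t)=\av{p\,\xi\cdot\bar\xi}_{M_t},\qquad r(t)=\av{p|\bar\xi|^2}_{M_t}.
\]

We apply Lemma~\ref{lem:mart} to $\Lambda(x,y)=\xi_x\cdot\xi_y$. To make this operator bounded, first keep only the islands with $\sum_x\xi_x(A)\leq N$. These sums are finite by mass transport, so we can let $N\to\infty$ in the identities below, by monotone convergence. As $\Lambda\cdot\Delta^2_z=p_z|\bar\xi_z|^2$, we have
\begin{equation}\label{eq:sample}
\av{\one_{\{t<t_z\leq t'\}}p_z(t_z)|\xi_z|^2}_{M_0}=\int_t^{t'}r+o(\eps).
\end{equation}
Closing $z$ changes the sum which defines $w$ by $\Lambda\cdot\Delta_z^1-2p_z|\xi_z|^2$. By \eqref{eq:close} and \eqref{eq:tau},
\[
|\Lambda\cdot(\Eu\Delta_z^1-\Delta^2_z)|\leq Cp_z|e_z|+q_z/p_z.
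\]
By Lemma~\ref{lem:small}, the mean of this error has time integral $o(\eps)$. Hence
\[
w(t)=y(t)+o(\eps),\qquad\text{where }y(t)\coloneqq w(T)+\int_t^Tr.
\]
Lemma~\ref{lem:small} also lets us replace both $p_z(t)$ and $p_z(t_z)$ by $1-|\sigma_z|^2$, at a cost $o(\eps)$. So \eqref{eq:sample} gives $a(t)\leq n+y(t)+o(\eps)$.

There are two consequences. First,
\[
\av{\mathrm{var}}_{M_t}\leq\Av{\sum_xP(z,x)|\xi_x-\xi_z|^2}_{M_t}\leq2a(t)-2w(t)\leq2n+o(\eps).
\]
Second, $w^2\leq ar$ by Cauchy--Schwarz, so $-y'=r\geq(1-o(1))y^2/(n+y)$. Since $y(T)\geq\theta^3n/2$, integration gives
\[
\log\frac{y(t)}{y(T)}\geq T-t-2\theta^{-3}-1.
\]
Now $n=\eul^{-T}\av{\one_{M_0}}$. Thus $y\geq c\eps$, and then $r\geq c'\eps$, on $[0,1]$. Using \eqref{eq:sample}, and Lemma~\ref{lem:mart} for $\Delta^3-\Delta^2$, we get
\begin{equation}\label{eq:two}
\av{\one_{\{t_z\leq1\}}(p_z|\bar\xi_z|^2)(t_z)}_{M_0}\geq c\eps,\qquad
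\av{\one_{\{t_z\leq1\}}\mathrm{var}_z(t_z)}_{M_0}\leq C\eps\eul^{-T}.
\end{equation}

\step{Step 3.} The restriction of $\xi$ to $M_t$ is a function of $V$ and $(M_{t'})_{t'\geq t}$. For any vertex $z\notin M_t$, define $p_z$, $\bar\xi_z$ and $\mathrm{var}_z$ as above, using the row $P^z$. Let $\iota_z$ indicate that $B(z,R)$ contains no candidate. On that event, making $z$ a candidate changes no other lead. So for any nonnegative function $f$ of $V$ and $(M_{t'})_{t'>t}$,
\[
\E\bigl[f;\,z\in M_0,\ t_z\in\dd t\bigr]=\frac\eps{1-\eps}\,\eul^{-t}\,\E[\pi_z\iota_zf]\,\dd t.
\]
Insert this in \eqref{eq:two} and use Markov's inequality. There are constants $c_1,C_1>0$ and a time $t\in[0,1]$ for which
\[
\mathcal Z=\{z\notin M_t:p_z|\bar\xi_z|^2\geq c_1,\ \mathrm{var}_z\leq C_1\eul^{-T}\}
\quad\text{satisfies}\quad\av{\one_{\mathcal Z}}\geq c_1.
\]

Let $\mathcal W$ be the symmetric Markov kernel of a lazy walk on $X$ with the same weight on all edges. Since $\Gamma$ is nonamenable, $\norm{\mathcal W}<1$ on $\ell^2(X)$. Set $\bar\xi=0$ off $\mathcal Z$. Mass transport gives
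\[
\avv{\mathcal W^{2k}(z,z')\one_{\mathcal Z}(z)\one_{\mathcal Z}(z')}=\av{(\mathcal W^k\one_{\mathcal Z})^2}\geq c_1^2/|\F|.
\]
Transporting to each finite island $A$ the quadratic form of the function $\bar\xi_\cdot(A)$, we also have
\[
\avv{\mathcal W^{2k}(z,z')\,\bar\xi_z\cdot\bar\xi_{z'}}\leq\norm{\mathcal W}^{2k}\av{|\bar\xi|^2}\leq\norm{\mathcal W}^{2k}|\F|.
\]
Fix $k$ large in terms of $c_1$. There are then $z\in\F$ and $z'\in B(z,2k)$ such that, with probability at least $c_2>0$, both lie in $\mathcal Z$ and $\bar\xi_z\cdot\bar\xi_{z'}\leq c_1/2$. On this event $|\bar\xi_z-\bar\xi_{z'}|^2\geq c_1$ and $p_z\geq c_1$.

Only finitely many pairs $(z,z')$ can occur. By Lemma~\ref{lem:overlap}, on part of the event we also have $\sum_y\min(P^z(y),P^{z'}(y))\geq c_3$, for a constant $c_3>0$. There,
\[
c_1c_3\leq2\,\mathrm{var}_z+2\,\mathrm{var}_{z'}\leq4C_1\eul^{-T}.
\]
This is false for large $T$.
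\end{proof}

\subsection{Proof of Theorem~\ref{thm:green}}\label{sec:end}
Let $\theta$ be as in Theorem~\ref{thm:crit}, and take $T$ from Proposition~\ref{prp:exp} for $\theta'=\theta/20$. Write $M=M_T$ and $\eta=\eps/K$. Let primes denote quantities for the same leads, but for $\zeta'=E'+\ii\eta'$ and coupling $\kappa$, where $|E'-E|$, $|\kappa-1|$ and $\eta'$ are at most $\eta$.

On $\ell^2(M)$ we have $Y\coloneqq S-S'=2\ii b\,\one_MG_MNG'_M\one_M$, with $\norm N\leq C\eta$. Also $\norm Y\leq2$, and $b\norm{\one_MG_M}_2^2\leq\av{\Im G_M(x,x)}$. By \eqref{eq:wegner},
\[
\norm Y_2^2\leq2\norm Y\,\norm N\,\norm{\sqrt b\,\one_MG_M}_2\,\norm{\sqrt b\,G_M'\one_M}_2\leq C\eta.
\]
In the same way, $\av{\sum_{y\in\hat X}P'(x,y)}_M\leq C\eta$.

Since $n\geq c\eps\eul^{-T}$, we can fix $K$ so that both bounds are at most $\theta'n$. Then fix $\eps$ so small that Proposition~\ref{prp:exp} holds and $D(T)\leq\theta'n$. Let $\mathcal G$ be the set of pairs in $M'\times M'$ for which $P'\leq4P$. Then $\norm{P'\one_{\mathcal G}}\leq4\theta'$. On the other pairs of $M'\times M'$ we have $P'\leq4|Y|^2$, and on all of $M\times M$ we have $P'\leq2P+2|Y|^2$. The new detuning is at most $4\theta'n$.

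Hence \eqref{eq:crit} holds for all these $(E',\kappa,\eta')$, with the same $n>0$. Theorem~\ref{thm:crit} gives $m(E',\eta')\geq n/2C$ as soon as $\eta'$ is small. \qed

\section{Epilogue: open questions}\label{sec:epi}
As in \cite{Kl,BS}, our lower bound is averaged over time and disorder, and concerns a positive fraction of the wave packet. We do not prove that the rescaled position has a limiting distribution. Theorem~\ref{thm:main} does not decide whether $\mathcal O$ is empty for a given graph, nor the spectral type outside $\mathcal O$. Finally, Lemma~\ref{lem:laws} needs a density, so singular laws such as the Bernoulli law are not covered.

\appendix
\section{Upper bounds and martingales}\label{sec:app}
\subsection{Upper bounds and derivatives}\label{sec:upper}
The first bound in \eqref{eq:basic} follows by integrating $\Im(V_x-\Sigma_x)^{-1}$. For the second, $\psi=G_M(\cdot,x)$ satisfies
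\[
(\eta+b\one_M(y))|\psi(y)|^2=\kappa\sum_{y'\sim y}\Im\overline{\psi(y)}\psi(y')+\delta_{xy}\Im\psi(x).
\]
Multiply by $w=\min(\eul^{c\eta d(x,\cdot)},N)$ and sum by parts. For small $c$, the currents contribute at most $\frac\eta2\sum w|\psi|^2$. Now let $N\to\infty$.

For $z\in M$, the equation for $G_M(\cdot,z)$ at $z$ shows that $\norm{G_M\delta_z}\geq c$. Hence $p_z\geq4b\eta\norm{G_M\delta_z}^2\geq c'\eta$. Fix $\eta$, $x$ and $y$. The sum over $z$ of the moduli of the possible jumps \eqref{eq:close} is therefore bounded, with exponentially small tails, uniformly in the state. If only the leads in a finite set are closed, $S(x,y)$ is the sum of its jumps. By strong resolvent convergence and these tail bounds, the same is true in the limit. The entries of $Q$ are also pure jump processes of finite variation. The compensation formula for jump processes thus applies to Lipschitz functions of $(S(x,y),Q(x,y))$. The differential inequalities of Section~\ref{sec:leads} are obtained by summing over $y$, and are understood in integrated form.

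\subsection{Proof of Lemma~\ref{lem:mart}}\label{sec:mart}
Let $\hat P_z$ be the restriction of $P(z,\cdot)/p_z$ to the leads, and let $d_z=\diag\hat P_z^{1/2}$. Since $\norm S=1$ and $|\tau|p_z\leq2$, each of the three kernels has the form $\Delta_z=d_zY_zd_z$ with $\norm{Y_z}\leq16$. The operator $d_z\Lambda d_z$ is positive and has trace at most one, so $|\Lambda\cdot\Delta_z|\leq16$.

Fix $L\geq128$. Multiply $\Delta_z$ by a continuous cutoff, equal to $1$ when $\norm{\hat P_z}_{\ell^2}\leq L^{-2}/2$ and to $0$ when $\norm{\hat P_z}_{\ell^2}\geq L^{-2}$. By Lemma~\ref{lem:small}, this changes both sides of the claim by $o(\eps)$. The kernel
\[
\Xi_t=\sum_{z\in M_0:\,t_z\leq t}\Delta_z(t_z)-\int_0^t\sum_{z\in M_r}\Eu\Delta_z(r)\,\dd r
\]
is a martingale, and it is continuous in $t$ for $\norm\cdot_2$. It suffices to prove that $|\tr(\Lambda\Xi_t)|\leq C\eps/L$ for all test kernels. The two signs are treated alike.

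Fix $N$. On test kernels of norm at most $N$, consider the concave functional
\[
\mathcal J_t(\Lambda)=\tr(\Lambda\Xi_t)+L\tr\log(1+\Lambda/L^2),
\]
and let $\mathcal J_t^*$ be its supremum. The second term lies between $0$ and $\av{\one_{M_0}}/L$. By weak compactness, $\mathcal J_t$ has a maximizer $\Lambda$ among the kernels determined by the data revealed at time $t$. Put $A=L^2+\Lambda$. The first order condition
\[
\tr\bigl((\Lambda'-\Lambda)(\Xi_t+LA^{-1})\bigr)\leq0
\]
extends, by conditional expectation, to every test kernel $\Lambda'$ of norm at most $N$. Let $Y=A^{-1/2}(\Lambda'-\Lambda)A^{-1/2}$ and $\phi(y)=y-\log(1+y)$. Multiplicativity of the Fuglede--Kadison determinant \cite{FK} gives $\tr\log(L^2+\Lambda')-\tr\log A=\tr\log(1+Y)$. Hence $\mathcal J_t(\Lambda')\leq\mathcal J_t(\Lambda)-L\tr\phi(Y)$. Since $\tr(\Lambda(\Xi_{t+h}-\Xi_t))=0$, we obtain
\begin{equation}\label{eq:J}
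\mathcal J_{t+h}(\Lambda')\leq\mathcal J^*_t+\tr(YZ)-L\tr\phi(Y),\qquad Z=A^{1/2}(\Xi_{t+h}-\Xi_t)A^{1/2}.
\end{equation}

For any value of the phase, $Z_z=A^{1/2}\Delta_z(t)A^{1/2}$ has Hilbert--Schmidt norm at most
\[
16\norm{d_zAd_z}_{\mathrm{HS}}\leq16\bigl(L^2\norm{\hat P_z}_{\ell^2}+1\bigr)\leq32.
\]
Compress $Z_z$ to $B(z,k)$. Let $Z_0$ be the sum of these compressions over the leads closed in $(t,t+h]$ which have no other such lead within distance $2k$. It is block diagonal, so $\norm{Z_0}\leq32$ and $\norm{Z_0}_2^2\leq32^2h\av{\one_{M_t}}$. Moreover
\[
\lim_{k\to\infty}\limsup_{h\downarrow0}h^{-1}\norm{Z-Z_0}_2^2=0.
\]
Indeed, $\Delta_z$ is right-continuous in mean square Hilbert--Schmidt norm. By the It\^o isometry, freezing and compressing the jumps therefore has a squared cost $h\,o(1)$ in this order of limits. For fixed $k$, the compensator of the compressed jumps and the closings which are not isolated have squared cost $O(h^2)$.

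For $|x|\leq L/4$ and $y>-1$ we have $xy\leq\frac L2\phi(y)+2x^2/L$. Integrating against the joint spectral measure $\tr(\one_{\dd x}(Z_0)\one_{\dd y}(Y))$, which is positive, gives
\[
\tr(YZ_0)\leq\tfrac L2\tr\phi(Y)+2\norm{Z_0}_2^2/L.
\]
The spectrum of $Y$ lies in $(-1,N]$, where $\phi(y)\geq c_Ny^2$. So also
\[
\tr(Y(Z-Z_0))\leq\tfrac L2\tr\phi(Y)+C_N\norm{Z-Z_0}_2^2.
\]
By \eqref{eq:J}, the upper right derivative of the continuous function $\mathcal J^*_t$ is at most $C\av{\one_{M_t}}/L$. Hence $\tr(\Lambda\Xi_t)\leq\mathcal J_t^*\leq C\eps/L$ for every test kernel of norm at most $N$, with $C$ independent of $N$. \qed

\begin{thebibliography}{99}
\bibitem{AW12} M.~Aizenman and S.~Warzel, \emph{Absolutely continuous spectrum implies ballistic transport for quantum particles in a random potential on tree graphs}, J. Math. Phys. \textbf{53} (2012), 095205.
\bibitem{BSS} J.~Batson, D.~A.~Spielman and N.~Srivastava, \emph{Twice-Ramanujan sparsifiers}, SIAM J. Comput. \textbf{41} (2012), 1704--1721.
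\bibitem{BO} S.~Becker and I.~Oltman, \emph{Disorder on the hyperbolic square lattice I: Anderson delocalization and absolutely continuous spectrum}, arXiv:2609.20798.
\bibitem{BS} A.~Boutet de Monvel and M.~Sabri, \emph{Ballistic transport in periodic and random media}, arXiv preprint (2022).
\bibitem{Bu} M.~B\"uttiker, \emph{Role of quantum coherence in series resistors}, Phys. Rev. B \textbf{33} (1986), 3020--3026.
\bibitem{FK} B.~Fuglede and R.~V.~Kadison, \emph{Determinant theory in finite factors}, Ann. of Math. \textbf{55} (1952), 520--530.
\bibitem{Gao} Y.~Gao, \emph{Quantum diffusion at fixed weak disorder in the three-dimensional Anderson model}, arXiv:2612.44282.
\bibitem{KV} V.~A.~Kaimanovich and A.~M.~Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. \textbf{11} (1983), 457--490.
\bibitem{KM} A.~S.~Kechris and B.~D.~Miller, \emph{Topics in orbit equivalence}, Lecture Notes in Math. 1852, Springer, 2004.
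\bibitem{Kl} A.~Klein, \emph{Spreading of wave packets in the Anderson model on the Bethe lattice}, Comm. Math. Phys. \textbf{177} (1996), 755--773.
\bibitem{KS} A.~Klein and C.~Sadel, \emph{Ballistic behavior for random Schr\"odinger operators on the Bethe strip}, J. Spectr. Theory \textbf{1} (2011), 409--442.
\bibitem{La} Y.~Last, \emph{Quantum dynamics and decompositions of singular continuous spectra}, J. Funct. Anal. \textbf{142} (1996), 406--445.
\bibitem{Ll} P.~Lloyd, \emph{Exactly solvable model of electronic states in a three-dimensional disordered Hamiltonian: non-existence of localized states}, J. Phys. C \textbf{2} (1969), 1717--1725.
\bibitem{Mi} N.~Minami, \emph{Local fluctuation of the spectrum of a multidimensional Anderson tight binding model}, Comm. Math. Phys. \textbf{177} (1996), 709--725.
\bibitem{OAI} OpenAI, \emph{Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three}, preprint (2026), github.com/openai/math.
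\bibitem{So} P.~Soven, \emph{Coherent-potential model of substitutional disordered alloys}, Phys. Rev. \textbf{156} (1967), 809--813.
\bibitem{Vi} B.~Vir\'ag, \emph{Anchored expansion and random walk}, Geom. Funct. Anal. \textbf{10} (2000), 1588--1605.
\end{thebibliography}
\end{document}
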